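# Dimension-Free Speedups in Quantum Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Subgradient descent minimizes an $L$-Lipschitz convex function to error $\epsilon$, from distance $R$, in $P^2$ steps, where $P=LR/\epsilon$. In high dimension, quantum algorithms can do no better in the worst case. We show that this barrier depends on the shape of the set of subgradients. If that set has Gaussian width at most $\kappa L$, with $\kappa\le P$, then $O(\kappa^{2/3}P^{4/3})$ quantum function evaluations suffice in every dimension. In particular, any maximum of $m$ affine functions can be minimized with $O(P^{4/3}\log^{1/3}m)$ evaluations, whereas randomized algorithms need $\Omega(P^2)$ queries even when given subgradients. The algorithm follows a focusing wave packet whose potential is cut off by an adaptively rising floor. We analyze it with a Lyapunov function in which the quantum fluctuations cancel, and implement it through the adversary bound.

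## 1 Introduction

Minimizing a Lipschitz convex function through an oracle is the basic task of black-box optimization. We study it in the formulation of Marsden, O'Carroll, Sidford, and Zhang [22], with noiseless access to function values.

**Problem 1.** Given $\epsilon>0$ and an oracle for a convex $L$-Lipschitz $f:\mathbb R^d\to\mathbb R$ that has a minimizer of Euclidean norm at most $R$, output $\hat x\in\mathbb R^d$ with $f(\hat x)\le\min f+\epsilon$. We write $P:=LR/\epsilon$ and assume $P\ge2$.

**Definition 1 (QEO).** An $\eta$-accurate *quantum evaluation oracle* for $f$ is the unitary $|z\rangle|y\rangle\mapsto|z\rangle|y\oplus\tilde f(z)\rangle$. Here $z$ is a point written in fixed-point binary, and $\tilde f(z)$ is a fixed-point number with $|\tilde f(z)-f(z)|\le\eta$.

All of our results hold with $\eta=\epsilon/\mathrm{poly}(d,P)$.

Given values and subgradients, the randomized query complexity of Problem 1 is $\min\{d,P^2\}$ up to logarithmic factors, attained by cutting plane methods and subgradient descent [14, 23]. Quantum algorithms cannot improve on it at either extreme. They need $\Omega(P^2)$ queries once $d\ge\tilde\Omega(P^4)$ [14], and $\tilde\Omega(d)$ queries when $P$ is a sufficiently large polynomial in $d$ [2, 8].

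Marsden et al. [22] showed that assumptions on the *shape* of gradient noise lead to better classical and quantum rates. Their quantum rates grow with $d$. They list this as a limitation, and point to lower bounds such as [14] as the reason for it. This raises the following question.

> *Is there a broad class of convex functions, on which subgradient descent is classically optimal, that quantum algorithms minimize polynomially faster in every dimension?*

Garg, Kothari, Netrapalli, and Sherif [14] observed a speedup for the functions $\max_i\pm x_i$, using Belovs's group testing algorithm [3], and asked for a richer class. That speedup relies on knowing the coordinate system. We answer the question with a rotation-invariant condition on the shape of the gradients themselves.

**Definition 2 (Width).** Let $\mathcal G$ be the set of all subgradients of a convex $L$-Lipschitz function $f$. We say $f$ has *width at most* $\kappa\ge1$ if
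$$\mathbb E\sup_{g\in\mathcal G}|\langle g,Z\rangle|\le\kappa L,\qquad Z\sim\mathcal N(0,I_d).$$

Every such $f$ has width at most $\sqrt d$. An average of Lipschitz losses of linear predictors has width at most $1$, and a maximum of $m$ such averages has width at most $1+\sqrt{2\ln m}$ (Appendix A).

### 1.1 Results

**A dimension-free speedup.** Our main result is the following.

**Theorem 1.** *If $f$ has width at most $\kappa=O(P)$, then Problem 1 can be solved with probability at least $2/3$ using $O(\kappa^{2/3}P^{4/3})$ QEO queries. The implied constant does not depend on $d$.*

**Corollary 2.** *If $f$ is a maximum of $m\ge2$ unknown $L$-Lipschitz affine functions and $\ln m\le P^2$, then $O(P^{4/3}\log^{1/3}m)$ QEO queries suffice.*

Already for $m=O(P^2)$, randomized algorithms need $\Omega(\min\{d,P^2\})$ value and subgradient queries on this class (Appendix A). To our knowledge, the best previous quantum bound for it in high dimension was $\tilde O(P^2)$. Theorem 1 also shows that any family of functions requiring $\Omega(P^2)$ quantum queries must have width $\Omega(P)$.

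**Lower dimensions.** The same process does better when $d$ is small.

**Theorem 3.** *If $f$ has width at most $\kappa$ and $\kappa^2d\le P^6$, then Problem 1 can be solved with probability at least $2/3$ using $O((\kappa^2d)^{1/6}P\log^2P)$ QEO queries.*

For maxima of polynomially many affine functions, Theorems 1 and 3 beat $\min\{d,P^2\}$ polynomially whenever $d\ge P^{6/5+\Omega(1)}$. Taking $\kappa=\sqrt d$ gives $\tilde O(d^{1/3}P)$ with no assumption on the shape of $f$.

**Short outputs.** Problem 1 does not restrict $\|\hat x\|$, and the output in Theorem 1 carries isotropic noise that may make it long. A short output can be obtained at the following price.

**Corollary 4.** *If $\kappa\le P$ and $d\le P^4$, one can also guarantee $\|\hat x\|=O(R)$ using $O(\kappa^{2/3}P^{4/3}+d^{1/3}P^{2/3})$ QEO queries.*

### 1.2 Additional related work

**Quantum convex optimization.** Quantum gradient estimation [16] lets value queries simulate subgradient queries, which yields $\tilde O(d)$-query algorithms [1, 6]. These match the classical first-order complexity. The speedups of [22, 24] concern the cost of gradient noise and depend polynomially on $d$. Childs [8] asks for the joint dependence on dimension and error. The hard instance of [14] builds on the wall construction of [5].

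**Dynamical algorithms.** Minimizing by Schrödinger evolution is the idea behind quantum Hamiltonian descent [18]. Its convergence for nonsmooth convex objectives was studied in [7, 19], using Lyapunov functions modeled on those for accelerated flows [25, 26]. The query bounds of [7] do not improve on subgradient descent. Our Lyapunov function belongs to the same family. What is new is the cancellation of its dimension-dependent part, and the rising floor that makes the evolution cheap. The operator we use is a standard linear invariant of a free particle (cf. [20]).

**The adversary bound.** We turn the dynamics into an algorithm using the state conversion theorem of Lee, Mittal, Reichardt, Špalek, and Szegedy [17], in the form given by Belovs and Yolcu [4]. Differentiating a Gram matrix to simulate continuous-time queries also appears in [17].

### 1.3 Notation

We rescale so that $L=R=1$, and assume $\kappa\le\sqrt d$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for Hilbert space norms, and $y_+=\max\{y,0\}$. Inner products are conjugate-linear in the first argument. On $L^2(\mathbb R^d)$, $x$ denotes position and $p=-i\nabla$ denotes momentum. For a vector of operators $\alpha$, we set $\|\alpha\psi\|^2=\sum_j\|\alpha_j\psi\|^2$.

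### 1.4 Paper organization

Section 2 outlines the argument. Section 3 defines the process and proves that it converges. Section 4 implements it with few queries and proves the results above. Section 5 concludes.

## 2 Technical overview

By binary search, it suffices to find a point where $f$ is nearly at most a given achievable target. Take the target to be $0$, and let $x^\star$ be a point of the unit ball that achieves it.

### 2.1 Overview of the dynamics

Let $t$ be the time remaining in the evolution. For a free particle, $x+tp$ is conserved. Analyses of accelerated flows track $|x+tp-x^\star|^2$, which for a wave packet includes quantum fluctuations proportional to $d$. We instead use
$$\alpha=x-x^\star+(t+ib)p ,$$
where $b>0$ is small. The operator $x+(t+ib)p$ annihilates a Gaussian packet that focuses to variance $b/2$ per coordinate at $t=0$. For that packet, $\|\alpha\psi\|=|x^\star|\le1$ in every dimension.

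Let $r=|t+ib|$. We show that a potential proportional to $f/r^3$ admits a Lyapunov function of the form $\frac12\|\alpha\psi\|^2+\mathrm{const}\cdot\langle f\rangle/r$. If $r$ shrinks from $Pb$ to $b$, then $\langle f\rangle$ falls from $O(1)$ to $O(1/P)$. The initial packet has standard deviation about $P\sqrt b$. By the width assumption, its average objective value is $O(1)$ when $b=1/(\kappa P)^2$.

### 2.2 Overview of the query bound

The adversary bound simulates a potential $V$ at cost about $\int\|V\psi\|\,ds$, after subtracting any known constant from $V$. This is expensive if $f$ fluctuates widely over the packet.

We therefore cut the potential off at a known floor $Q$, and use essentially $V=(c/r^2)Y_+$ with $Y=\beta f-Q$. Here $\beta=\sqrt c/r$ and $c=(Pb)^{2/3}$. Weak measurements raise $Q$ at an average rate proportional to $Y_+^2$, but never above the current value of $\beta f$. Thus $Y_++Q$ does not change when the floor rises, and the Lyapunov function bounds the total rise.

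It follows that $Y_+^2$ is $O(1)$ on average. The parameters are chosen so that the measurements add only $O(1)$ to the Lyapunov function. The leading cost is then
$$\int \frac{c}{r^2}\,ds=O(c/b)=O(\kappa^{2/3}P^{4/3}).$$

## 3 A focusing wave packet with a rising floor

Throughout Sections 3 and 4 we fix $P\ge2$, a target $f_0\ge f(0)-2$, and a parameter
$$D\ge\kappa\min\{\kappa P,\sqrt d\}.\tag{1}$$
Until Section 4.3 we assume that $f(x^\star)\le f_0$ for some $|x^\star|\le1$. The process does not depend on $x^\star$.

### 3.1 The process

**The objective.** Let $0<\eta\le1$ and $F^0(x)=\max\{f(x)-f_0,\ 2|x|-4d\}$. Define $F=F^0*\rho-2\eta$, where $\rho$ is a fixed smooth probability density supported in the ball of radius $\eta$. Then $F$ is convex and $2$-Lipschitz, its derivatives of every positive order are bounded, and
$$F^0-4\eta\le F\le F^0,\qquad F(x^\star)\le0.\tag{2}$$
Since $f(x)-f_0\le|x|+2$, the value $F(x)$ does not depend on $f$ when $|x|\ge4d+3$.

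**The schedule.** Set
$$b=\frac1{PD},\qquad c=D^{-2/3}\le1,\qquad T=\sqrt{D^{-2}-b^2}.$$
For $s\in[0,T]$, let
$$t=T-s,\qquad r=\sqrt{t^2+b^2},\qquad \beta=\sqrt c/r.$$
With a dot denoting $d/ds$, these satisfy
$$c\beta(0)=1,\qquad c\beta(T)=P,\qquad \dot\beta=\frac{\beta t}{r^2},\qquad\int_0^T\frac b{r^2}\,ds\le\frac\pi2.\tag{3}$$

**The wall and the measurement.** Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has $\chi'\le2$. Let $\phi(y)=\int_{-\infty}^y\chi$, so that $(y-1)_+\le\phi(y)\le y_+$. Let $N=\lceil19d^{3/2}P/c\rceil$, and define
$$M_h(y)=\frac{\chi(y-h-1)}{\sqrt{2N}}\quad(1\le h\le N),\qquad M_0(y)=\Big(1-\sum_{h\ge1}M_h(y)^2\Big)^{1/2}.$$
We write $\bar y=\min\{y_+,N\}$.

**Lemma 1.** *For every real $y$:*

1. *If $M_h(y)\ne0$, then $\phi(y-h)+h=\phi(y)$.*
2. $\sum_{h\ge0}M_h'(y)^2\le4/N$.
3. $\sum_{h\ge1}M_h(y)^2\le\bar y/(2N)$ *and* $\sum_{h\ge1}hM_h(y)^2\ge(\bar y-3)_+^2/(4N)$.

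*Proof.* The first claim is trivial for $h=0$. For $h\ge1$, $M_h(y)\ne0$ implies $y-h>1$, and $\phi'=1$ on $[1,\infty)$.

For the second claim, at most one $h\ge1$ has $M_h'(y)\ne0$, and it contributes at most $2/N$. Since $M_0\ge1/\sqrt2$, we also have $|M_0'|=|M_hM_h'|/M_0\le\sqrt2/N$.

For the third claim, at most $\bar y$ indices $h\ge1$ have $M_h(y)\ne0$. Moreover, $M_h(y)^2=1/(2N)$ for every $1\le h\le\min\{N,y-2\}$, and there are at least $\bar y-3$ such indices. ∎

The following is a mathematical process. Section 4 produces its final state with few queries.

> **Algorithm 1: FocusingDescent**
>
> 1. Set $Q=0$ and $b'=b+1/d$. Start in the unit vector $\psi_0\propto\exp\!\big(-i|x|^2/(2(T+ib'))\big)$.
> 2. Draw a Poisson clock on $[0,T]$ with intensity $\nu(s)=Nb/(cr^2)$.
> 3. Write $Y=\beta F(x)-Q$. Between rings of the clock, evolve by
> $$i\dot\psi=H\psi,\qquad H=\tfrac12|p|^2+V,\qquad V=\frac c{r^2}\,\phi(Y).$$
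> 4. At each ring, perform the measurement with operators $M_0(Y),\dots,M_N(Y)$. On outcome $h$, replace $Q$ by $Q+h$.
> 5. At time $T$, measure the position $X$.

For a fixed clock, the state $\Psi(s)$ is a finite direct sum of unnormalized branches $\psi_{\mathbf h}(s)$, indexed by the list $\mathbf h$ of outcomes so far. On branch $\mathbf h$, the floor $Q$ equals the sum of the entries of $\mathbf h$. For a function $G(x,Q)$, write
$$\langle G\rangle=\sum_{\mathbf h}\int G\,|\psi_{\mathbf h}|^2\,dx.$$
When applied to such quantities, $\mathbb E$ averages over the clock.

The potential is smooth and has bounded spatial derivatives of every positive order. Its propagator therefore exists and preserves Schwartz functions [13], as does multiplication by $M_h(Y)$. This justifies the differentiations below.

### 3.2 A dimension-free Lyapunov function

Let $\zeta=t+ib$ and $\alpha=x-x^\star+\zeta p$, and define
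$$\mathcal L(s)=\frac12\sum_{\mathbf h}\|\alpha\psi_{\mathbf h}\|^2+c\,\langle\phi(Y)+Q\rangle .$$
The quantities $\|\alpha\psi_{\mathbf h}\|^2$, $\phi(Y)$, and $Q$ are all nonnegative. The next lemma is the only place where the width is used.

**Lemma 2.** $\mathcal L(0)\le6$.

*Proof.* We have $(x+(T+ib')p)\psi_0=0$, and $|\psi_0|^2$ is the density of $\mathcal N(0,\theta I)$ with $\theta=(T^2+b'^2)/(2b')$. Hence $\|p\psi_0\|^2=d/(2b')$ and
$$\|\alpha\psi_0\|=\|(-x^\star-ip/d)\psi_0\|\le1+(2db')^{-1/2}\le1+1/\sqrt2 .$$

Next we bound $\theta$. If $D\ge\kappa^2P$, then $\kappa^2/D^2\le b$. If $D\ge\kappa\sqrt d$, then $\kappa^2/D^2\le1/d$. So (1) gives $\kappa^2T^2\le b'$ in either case. Since $D\ge\kappa^2$ and $d\ge\kappa^2$, we also have $\kappa^2b'\le2$. Therefore $\kappa^2\theta\le3/2$.

At time $0$ we have $Q=0$ and $c\beta=1$, so
$$c\,\phi(Y)\le F_+\le2+|f(x)-f(0)|+(2|x|-4d)_+ .$$
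The subgradient inequalities at $0$ and $x$ give $|f(x)-f(0)|\le\sup_{g\in\mathcal G}|\langle g,x\rangle|$, whose mean is at most $\kappa\sqrt\theta$. Also $(2|x|-4d)_+\le|x|^2/(4d)$, whose mean is $\theta/4$. Altogether,
$$\mathcal L(0)\le\tfrac12(1+1/\sqrt2)^2+2+\sqrt{3/2}+3/8<6.\qquad∎$$

**Lemma 3.** *$\mathcal L$ is nonincreasing between rings, and it increases by at most $8c/N$ at each ring. Consequently $\mathbb E\,\mathcal L(T)\le19$.*

*Proof.* Consider one branch $\psi$ between rings. We have $\partial_s\alpha+i[H,\alpha]=-p+p-\zeta\nabla V=-\zeta\nabla V$. Thus
$$\frac d{ds}\frac12\|\alpha\psi\|^2=-\mathrm{Re}\langle\zeta\nabla V\psi,\alpha\psi\rangle=-t\langle\psi,(x-x^\star)\cdot\nabla V\psi\rangle-r^2\,\mathrm{Re}\langle\nabla V\psi,p\psi\rangle .$$
Since $c\phi(Y)=r^2V$, we also have
$$\frac d{ds}\langle\psi,c\phi(Y)\psi\rangle=c\dot\beta\langle\psi,\chi(Y)F\psi\rangle+r^2\,\mathrm{Re}\langle\nabla V\psi,p\psi\rangle .$$
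By (3), $t\nabla V=c\dot\beta\chi(Y)\nabla F$. Adding the two identities and summing over branches gives
$$\dot{\mathcal L}=c\dot\beta\,\big\langle\chi(Y)\,[F-(x-x^\star)\cdot\nabla F]\big\rangle\le0 .$$
The inequality holds because convexity and (2) bound the bracket by $F(x^\star)\le0$.

At a ring, Lemma 1(1) shows that $\langle\phi(Y)+Q\rangle$ is unchanged. For the other term,
$$\alpha M_h\psi=M_h\alpha\psi-i\zeta(\nabla M_h)\psi,$$
where the gradient is taken in $x$. The cross terms cancel on summing over $h$, since $\sum_hM_h\nabla M_h=0$. (This is the IMS localization identity [10].) By Lemma 1(2) and $r^2\beta^2=c$,
$$\sum_h\|\alpha M_h\psi\|^2-\|\alpha\psi\|^2=r^2\beta^2\int|\nabla F|^2\sum_hM_h'(Y)^2\,|\psi|^2\,dx\le\frac{16c}N\|\psi\|^2 .$$
Finally, by (3) the expected number of rings is at most $\pi N/(2c)$. Hence $\mathbb E\,\mathcal L(T)\le6+4\pi<19$. ∎

We now derive the guarantees of the process.

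**Lemma 4.** *The output of Algorithm 1 satisfies $\mathbb E\,F(X)_+\le20/P$ and $\mathbb E|X-x^\star|^2\le38+bd$. Moreover,*
$$\int_0^T\frac b{r^2}\,\mathbb E\langle1+\bar Y^2\rangle\,ds\le200.\tag{4}$$

*Proof.* At time $T$,
$$c(\phi(Y)+Q)\ge c(\beta F-1)_+\ge PF_+-1 .$$
At that time we also have $\zeta=ib$, so
$$\|\alpha\psi\|^2=\|(x-x^\star)\psi\|^2+b^2\|p\psi\|^2-bd\|\psi\|^2 .$$
The first two claims now follow from Lemma 3.

Each ring increases $\langle Q\rangle$ by $\langle\sum_hhM_h(Y)^2\rangle$, evaluated just before the ring. The compensation formula for Poisson processes and Lemma 1(3) give
$$19\ge c\,\mathbb E\langle Q\rangle_{s=T}=c\int_0^T\nu\,\mathbb E\Big\langle\sum_hhM_h(Y)^2\Big\rangle ds\ge\frac14\int_0^T\frac b{r^2}\,\mathbb E\langle(\bar Y-3)_+^2\rangle\,ds .$$
Since $1+\bar Y^2\le19+2(\bar Y-3)_+^2$, the left side of (4) is at most $19\pi/2+152<200$. ∎

## 4 Implementing the process with few queries

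### 4.1 State conversion

We use the following form of the adversary upper bound [4, 17]. We include the short argument of [4] for completeness.

**Lemma 5.** *Let $\mathcal A$ be a finite set of strings $a=(a_z)_z$ over a finite alphabet, and let $\tau_a$ be unit vectors. Suppose there are vectors $u_{a,z},v_{a,z}$ such that, for all $a,a'\in\mathcal A$,*
$$1-\langle\tau_a,\tau_{a'}\rangle=\sum_{z:\,a_z\ne a'_z}\langle u_{a,z},v_{a',z}\rangle,\qquad\sum_z\|u_{a,z}\|^2\le W,\qquad\sum_z\|v_{a,z}\|^2\le W .$$
*Then for every integer $q\ge1$, some $q$-query quantum algorithm, given the oracle for any $a\in\mathcal A$, prepares a state within $2\sqrt{W/q}$ of $\tau_a$ tensored with a fixed vector.*

*Proof.* There are finitely many vectors, so we may work in finite-dimensional spaces. Let $\mathcal O_a$ be the XOR oracle for $a$, which is an involution. Put $u_a=\sum_z|z\rangle|0\rangle u_{a,z}$, and define $v_a$ likewise. The hypothesis says that
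$$1-\langle\tau_a,\tau_{a'}\rangle=\langle u_a,(I-\mathcal O_a\mathcal O_{a'})v_{a'}\rangle .$$
Exchanging $a$ with $a'$ and conjugating shows that the same identity holds with $u$ and $v$ exchanged. Let
$$w_a=\tfrac12(u_a+v_a)\oplus\tfrac12\mathcal O_a(u_a-v_a),$$
so that $\|w_a\|^2\le W$. Averaging the two identities gives
$$1+\langle\mathcal O_aw_a,\mathcal O_{a'}w_{a'}\rangle=\langle\tau_a,\tau_{a'}\rangle+\langle w_a,w_{a'}\rangle .$$
Fix a unit vector $\xi$. The families $\xi\oplus\mathcal O_aw_a$ and $\tau_a\oplus w_a$ have the same Gram matrix. Hence a single unitary $U$ maps the first to the second for every $a$.

Start from $q^{-1/2}\big(\sum_{j=1}^q|j\rangle\xi\oplus w_a\big)$. For $j=1,\dots,q$, apply the oracle to the second summand, and then apply $U$ to slot $j$ together with the second summand. The result is $q^{-1/2}\big(\sum_j|j\rangle\tau_a\oplus w_a\big)$. The algorithm applies these same operations with $w_a$ omitted from the initial state. Omitting $q^{-1/2}w_a$ at the start and at the end costs at most $2\sqrt{W/q}$. ∎

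### 4.2 The Gram matrix of the process

We first make the process depend only on the oracle's answers. Partition the box $\mathcal B=[-8d,8d]^d$ into dyadic cubes of diameter at most $\eta$. Let $a_z=\tilde f(z)$ be the oracle's answer at the center $z$ of a cube. On that cube, put
$$\tilde F=\max\{a_z-f_0,\ 2|z|-4d\}.$$
Outside $\mathcal B$, put $\tilde F=F$, which does not depend on $f$. Then $|\tilde F-F|\le7\eta$ everywhere.

Let $\tilde\Psi$ and $\tilde Y$ be the result of running Algorithm 1 with $\tilde F$ in place of $F$. This is well defined because the potential changes by a bounded function. On $\mathcal B$ we have $\tilde F\le19d^{3/2}$, and hence $\tilde Y\le N$.

Regard the final state as a function of the clock. It is then a unit vector $\tau_a$ in the Hilbert space of square-integrable functions of the clock, the outcome list, and $x$. This space does not depend on $a$.

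**Lemma 6.** *If $\eta\le1/\mathrm{poly}(d,P,D)$, then $\tau_a$ is within $1/100$ of the final state of the unrounded process. Moreover, (4) holds for the rounded process with $201$ in place of $200$.*

*Proof.* The two potentials differ by at most $7\eta c\beta/r^2$, whose integral over $[0,T]$ is at most $11\eta P/b$. By Lemma 1(2), the isometries applied at a ring differ by at most $14\eta\beta(T)$. The number of rings is Poisson with mean at most $\pi N/(2c)$. Duhamel's formula and the triangle inequality therefore give
$$\delta:=\sup_s\big(\mathbb E\|\tilde\Psi(s)-\Psi(s)\|^2\big)^{1/2}\le\eta\cdot\mathrm{poly}(d,P,D).$$
The function $\bar Y$ takes values in $[0,N]$, and rounding changes it by at most $7\eta\beta(T)$. So the left side of (4) changes by at most $\frac\pi2\big(2N^2\delta+14N\eta\beta(T)\big)$. Both claims follow for small enough $\eta$. ∎

Let $\mathcal A$ be the finite set of answer strings that can arise from a function satisfying the assumptions of Section 3.

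**Lemma 7.** *The states $(\tau_a)_{a\in\mathcal A}$ satisfy the hypothesis of Lemma 5 with $W=O(PD^{1/3}+D^{2/3})$.*

*Proof.* Run the rounded process for $a$ and $a'$ with the same clock, and use primes for the second run. Branches with the same outcome list have the same floor.

Between rings, the two Hamiltonians differ by the bounded function $\tilde V-\tilde V'$. So the inner product of corresponding branches changes at rate $i\langle\tilde\psi,(\tilde V-\tilde V')\tilde\psi'\rangle$. At a ring, the total change over the resulting branches is
$$\Big\langle\tilde\psi,\Big(\sum_hM_h(\tilde Y)M_h(\tilde Y')-1\Big)\tilde\psi'\Big\rangle .$$
The two runs start in the same state. Averaging over the clock therefore gives
$$\langle\tau_a,\tau_{a'}\rangle-1=\int_0^T\mathbb E\sum_{\mathbf h}\int\overline{\tilde\psi_{\mathbf h}}\;k_s(\tilde Y,\tilde Y')\;\tilde\psi'_{\mathbf h}\,dx\,ds,\tag{5}$$
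where
$$k_s(y,y')=\frac b{r^2}\left[\frac{ic}b\big(\phi(y)-\phi(y')\big)+\frac Nc\Big(\sum_hM_h(y)M_h(y')-1\Big)\right].$$
Since $k_s(y,y)=0$, only cubes with $a_z\ne a'_z$ contribute to (5). On those cubes, $\tilde Y,\tilde Y'\le N$.

We now factor $k_s$ for $y,y'\le N$. Let $\mathbf M=(M_1,\dots,M_N)$ and $\mu=1-M_0$. By Lemma 1(3),
$$0\le N\mu(y)\le N|\mathbf M(y)|^2\le\bar y/2 .$$
Moreover,
$$N\Big(\sum_hM_h(y)M_h(y')-1\Big)=\sqrt N\,\mathbf M(y)\cdot\sqrt N\,\mathbf M(y')-N\mu(y)-N\mu(y')+N\mu(y)\,\mu(y').$$
Each of these four terms is an inner product of a function of $y$ with a function of $y'$. The two factors have squared norms at most $1+\bar y^2$ and $1+\bar y'^{\,2}$, respectively. The same is true of the two terms in $\phi(y)-\phi(y')$, because $0\le\phi(y)\le\bar y$. Taking direct sums, we obtain $-k_s(y,y')=\langle A_s(y),B_s(y')\rangle$ with
$$\|A_s(y)\|^2,\ \|B_s(y)\|^2\le\frac b{r^2}\Big(\frac{2c}b+\frac4c\Big)(1+\bar y^2).$$

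Let $u_{a,z}$ be $A_s(\tilde Y)\tilde\psi_{\mathbf h}(s,x)$, viewed as a function of the clock, $s$, $\mathbf h$, and $x$, and restricted to $x$ in the cube of $z$. Define $v_{a,z}$ in the same way using $B_s$. Then (5) is the identity required by Lemma 5. By Lemma 6, we may take
$$W=201\,(2c/b+4/c).$$
Finally, $c/b=PD^{1/3}$ and $1/c=D^{2/3}$. ∎

### 4.3 Putting it all together

**Proposition 1.** *Let $f_0\ge f(0)-2$, and let $D\le\mathrm{poly}(d,P)$ satisfy (1). There is an algorithm making $O(PD^{1/3}+D^{2/3})$ QEO queries with the following guarantee. If $\min_{|x|\le1}f(x)\le f_0$, then with probability at least $1/2$ its output satisfies*
$$f(\hat x)\le f_0+201/P\qquad\text{and}\qquad|\hat x|^2=O\big(1+d/(PD)\big).$$

*Proof.* By Lemmas 5 and 7, we can prepare $\tau_a$ to error $1/100$ within the stated number of queries. Measure the position, rounded to distance $\eta$, and output the result.

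For the unrounded process, Lemma 4 and Markov's inequality show that, with probability at least $4/5$,
$$F(X)\le200/P\qquad\text{and}\qquad|X-x^\star|^2\le380+10bd .$$
By Lemma 6, the two approximations of the state reduce this probability by at most $1/25$. On this event, (2) gives $f(\hat x)\le f_0+200/P+5\eta$, and we may assume $5\eta\le1/P$. ∎

*Proof of Theorems 1 and 3.* We maintain numbers $\ell$ and $w$, and a point of value at most $\ell+w$. We aim to keep $\ell\le\min f$. Initially $\ell=\tilde f(0)-1-\eta$, $w=2$, and the point is the origin. Assume $\eta\le\epsilon/24$.

While $w>\epsilon$, perform the following stage.

1. Set $f_0=\ell+w/3$. Run Proposition 1 several times with $804/w$ in place of $P$, and query each output.
2. If some output has reported value at most $f_0+w/4+\eta$, keep it. Its true value is at most $\ell+2w/3$.
3. If no output does, replace $\ell$ by $f_0$.
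4. Replace $w$ by $2w/3$.

The inequality $\ell\le\min f$ can first fail only in a stage where $\min f\le f_0$ and every run fails. Number the stages $j=0,1,\dots$ from last to first, and use $j+3$ runs in stage $j$. The total failure probability is at most $1/4$. If there is no failure, the final point is $\epsilon$-optimal.

Stage $j$ has parameter $P_j=O((2/3)^jP)$. For Theorem 1, take $D=\kappa^2P_j$ in that stage. The total number of queries is
$$\sum_j(j+3)\,O\big(\kappa^{2/3}P_j^{4/3}+\kappa^{4/3}P_j^{2/3}\big)=O\big(\kappa^{2/3}P^{4/3}+\kappa^{4/3}P^{2/3}\big),$$
and the first term dominates when $\kappa=O(P)$.

For Theorem 3, take $D=\kappa\sqrt d$ in every stage. The total is
$$O\big((\kappa^2d)^{1/6}P+(\kappa^2d)^{1/3}\log^2P\big),$$
which gives the claim when $\kappa^2d\le P^6$. ∎

*Proof of Corollaries 2 and 4.* Corollary 2 is Theorem 1 with $\kappa=1+\sqrt{2\ln m}$.

For Corollary 4, first run the search above to accuracy $\epsilon/2$. With probability at least $3/4$, the number $f_0=\ell+w$ lies in $[\min f,\min f+\epsilon/2]$. Now run Proposition 1 four times with this target, with $804P$ in place of $P$, and with $D=\max\{804\kappa^2P,\ d/P\}$. Among the outputs that meet its norm bound, which is now $O(1)$, return the one of least reported value. This point is $\epsilon$-optimal with probability at least $3/4-1/16>2/3$. Since $D=O(P^3)$, the additional cost is
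$$O(PD^{1/3})=O\big(\kappa^{2/3}P^{4/3}+d^{1/3}P^{2/3}\big).\qquad∎$$

## 5 Conclusion

Small Gaussian width of the subgradients suffices for a polynomial quantum speedup over subgradient descent in every dimension. The condition covers all maxima of polynomially many affine functions, including the standard classically hard instances.

The results have three limitations:

- They bound queries only. We do not bound the gate complexity of the unitary in Lemma 5.
- They use function values. They do not apply to the gradient-only stochastic oracles of [22], and they do not settle the classical open problem posed there.
- We have no matching lower bound. For maxima of affine functions, we do not know whether the exponent $4/3$ can be reduced to $1$.

It is also open whether a dimension-free speedup is possible when the output must lie in the ball of radius $R$.

## A Examples of small width and the classical lower bound

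**Width bounds.** Definition 2 uses the Gaussian width [15] of the symmetrized subgradient set. It bounds the error of Gaussian smoothing, for which the worst-case factor $\sqrt d$ is standard [11, 21]. Take $L=1$, and write $S_f(Z)=\sup_{g\in\mathcal G}|\langle g,Z\rangle|$.

- Always $S_f(Z)\le|Z|$, so the width is at most $\sqrt d$.
- If $f(x)=\varphi(\langle e,x\rangle)$, with $\varphi$ convex and $1$-Lipschitz and $|e|\le1$, then $S_f(Z)\le|\langle e,Z\rangle|$. So the width is at most $1$. This includes affine functions.
- Subgradients of an average are averages of subgradients [12]. So averaging functions of width at most $\kappa$ preserves that bound.
- Subgradients of $\max_{j\le m}f_j$ are convex combinations of subgradients of the $f_j$, so $S_f\le\max_jS_{f_j}$. Each $S_{f_j}$ is $1$-Lipschitz. Gaussian concentration and the sub-Gaussian maximal inequality [9] then give width at most $\kappa+\sqrt{2\ln m}$ when each $f_j$ has width at most $\kappa$.

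**The classical lower bound.** Let $n=\min\{d,\lfloor0.9P^2\rfloor\}$, and let $f_\sigma(x)=\max_{i\le n}\sigma_ix_i$ for $\sigma\in\{\pm1\}^n$. The proof of [14, Theorem 3] shows that a randomized algorithm needs $\Omega(n)$ value and subgradient queries to $f_\sigma$, at arbitrary points, to recover $\sigma$.

Now consider $\max\{f_\sigma,-1/\sqrt n\}$. It is a maximum of $n+1$ affine functions, and it is minimized at the unit vector $-\sigma/\sqrt n$. One query to it can be simulated by one query to $f_\sigma$. Since $\epsilon<1/\sqrt n$, every $\epsilon$-optimal point $x$, whatever its norm, satisfies $\sigma_ix_i<0$ for all $i\le n$ and hence determines $\sigma$. This gives the randomized lower bound $\Omega(\min\{d,P^2\})$ on the class in Corollary 2.
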